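\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\def\ZZ{\mathbb Z}\def\RR{\mathbb R}\def\QQ{\mathbb Q}
\def\ep{\varepsilon}\def\mm{\mathfrak m}

\begin{document}
\title[]{Sums of four shifted squares \\ and ellipsoids with irrational centre}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} We prove that for every $\alpha\in\RR^4\setminus\QQ^4$ the gaps between the numbers $(x_1-\alpha_1)^2+\dots+(x_4-\alpha_4)^2$, with integers $x_i>\alpha_i$, tend to zero. Five squares were previously needed. We also show that a rational ellipsoid of dimension $d\geq4$ with a generic algebraic centre has lattice point remainder $O(R^{d/2-\delta})$, which is below the square root of the volume.

\section{Introduction}

Let $Q$ be a positive definite quadratic form in $d$ variables with rational coefficients, let $\alpha\in\RR^d$, and write
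\[
P(R)=\#\{x\in\ZZ^d: Q(x-\alpha)\leq R^2\}-{\rm vol}\{x\in\RR^d:Q(x)\leq R^2\}.
\]
If $\alpha$ is rational, the numbers $Q(x-\alpha)$ lie in an arithmetic progression, and hence $P(R)=\Omega(R^{d-2})$. For irrational $\alpha$ this obstruction disappears, and two questions arise. Do the gaps between these numbers tend to zero? How small is $P(R)$? In this paper we answer the first question for four squares, and we obtain an exponent below $d/2$ in the second.

\smallskip
For sums of squares, the first question is the quadratic case of Waring's problem with shifts, posed by Chow \cite{Ch}, who observed that five variables suffice. Five is also the number of variables in G\"otze's theorem \cite{Go} on irrational positive definite forms, which followed the work of Bentkus-G\"otze \cite{BG}. In the indefinite case three variables suffice, by Margulis-Mohammadi \cite{MM}. As to the second question, the mean square results of Bleher-Bourgain \cite{BB}, Kang-Sobolev \cite{KS} and Han-Kang-Kim-Lim \cite{HKKL} suggest the exponent $(d-1)/2$ for suitably Diophantine centres. Jarn\'ik \cite{Ja} obtained $O(R^{d/2+\ep})$ for almost all real diagonal forms; see \cite{No} and \cite{IKKN} for surveys of related results. Both questions meet the same barrier. Bounding the theta series in absolute value cannot give an error smaller than $R^{d/2}$, and for $d=4$ this is already the expected number of values in a unit interval.

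\smallskip
We say that $\alpha$ is of {\it Roth type} if for every $\ep>0$
\[
\|m\cdot\alpha\|\gg_\ep|m|^{-d-\ep}\qquad(0\neq m\in\ZZ^d),
\]
where $\|\cdot\|$ is the distance to the nearest integer point. By Schmidt's theorem \cite[Chapter VI]{Sc}, this holds if $1,\alpha_1,\dots,\alpha_d$ are algebraic and linearly independent over $\QQ$.

\medskip
{\bf Theorem 1.} {\sl Let $\alpha\in\RR^4\setminus\QQ^4$ and $\eta>0$. For every sufficiently large real $X$ there are integers $x_i>\alpha_i$ such that}
\[
|(x_1-\alpha_1)^2+\dots+(x_4-\alpha_4)^2-X|<\eta.
\]

{\bf Theorem 2.} {\sl Let $d\geq4$ and let $\alpha$ be of Roth type. Then}
\[
P(R)\ll_{Q,\alpha} R^{d/2-\delta},\qquad \delta=1/(20d^2).
\]

Theorem 1 requires no Diophantine condition. In Chow's notation it says that $s_1(2)\leq4$. Two squares never suffice, since they take only $O(X)$ values up to $X$; the case of three squares remains open. As far as we know, Theorem 2 gives the first explicit ellipsoids of dimension $d\geq4$ with remainder $o(R^{d/2})$. We have not optimized $\delta$. For $d=4$, $\alpha$ of Roth type and $0<\eta\leq1$, it yields
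\[
\#\{x\in\ZZ^4:X<|x-\alpha|^2\leq X+\eta\}=\pi^2\eta X+O(X^{1-1/640}).
\]

In both proofs we restrict the theta series to a thin shell before taking absolute values. This is a form of van der Corput's inequality, used for twisted horocycle integrals by Venkatesh \cite{Ve}. The square of the restricted series is expanded in a Fourier series in $\alpha$, and its terms are treated by Weil's bound, as in Str\"ombergsson-Vishe \cite{SV}. A separate geometric argument controls the terms which do not oscillate because of rational relations among the $\alpha_i$. When $\alpha$ is very close to a rational point we use a theorem of Sardari \cite{Sa}.

\section{Notation}

After rescaling we have $Q(x)=x\cdot Gx$ with a symmetric integer matrix $G$. We put $\omega=2G\alpha$, $e(z)=e^{2\pi iz}$ and $\hat f(t)=\int f(u)e(-tu)\,du$. The constants $\ep>0$ and $J$ are arbitrarily small and arbitrarily large, respectively, and a quantity is {\it negligible} if it is $O(R^{-J})$. Let
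\[
X=R^2,\qquad 4\leq H\leq R^{1/10},\qquad Y=X/H,\qquad L=R/\sqrt H.
\]
Implied constants may depend on $Q,\alpha,\ep,J$ and on fixed smooth functions, but not on $R$ or $H$.

\smallskip
Fix $w\in C_c^\infty(\RR^d)$ and $V\in C_c^\infty(-1,1)$, both non-negative, with $V=1$ on $[-1/2,1/2]$. Write $V_Y(u)=V((u-X)/Y)$, $v(x)=w(x/R)V_Y(Q(x))$ and
\[
\theta(t)=\sum_{x\in\ZZ^d}w\Big(\frac{x-\alpha}{R}\Big)e(tQ(x-\alpha)),\qquad
S(t)=\sum_{x\in\ZZ^d}v(x-\alpha)e(tQ(x-\alpha)).
\]
By Fourier inversion
\begin{equation}\label{conv}
S(t)=\int\hat V(u)e(-uH)\theta(t+u/Y)\,du.
\end{equation}
We also define
\[
B(m,\xi)=\int_{\RR^d}v(x+m/2)v(x-m/2)e(-2x\cdot G\xi)\,dx,
\]
which vanishes unless $|m|\ll R$. The support of $v$ has volume $O(R^d/H)$, and the derivatives of $v$ of order $k$ are $O((H/R)^k)$. Hence partial integration gives
\begin{equation}\label{Bder}
\partial_m^i\partial_\xi^jB(m,\xi)\ll\frac{R^d}{H}\Big(\frac HR\Big)^{|i|}R^{|j|}\Big(1+\frac{R|\xi|}{H}\Big)^{-J}.
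\end{equation}

To coprime positive integers $a,c$ we attach the integers $b,h$ with
\[
ah-bc=1,\qquad 0\leq b<a,\qquad 1\leq h\leq c.
\]
Let $L/H\leq C\leq L$, $C\leq c\leq2C$ and $|\beta|\leq1/(CL)$. For $p,q\in\ZZ^d$ we write
\begin{equation}\label{mxi}
m=cq+hp,\qquad\xi=-p/c-\beta m,\qquad F_{p,q}(h,c)=B(m,\xi).
\end{equation}
Then
\begin{equation}\label{pq}
|p|\ll H^{-1/2}\big(R|\xi|+H|m|/R\big),\qquad |q|\leq|m|/c+|p|.
\end{equation}
Therefore
\begin{equation}\label{tail}
F_{p,q}\ll\frac{R^d}{H}\Big(1+\frac{|p|}{\sqrt H}\Big)^{-J},\quad\text{and}\quad F_{p,q}=0\ \text{ unless }\ |q|\ll H^{3/2}+|p|.
\end{equation}
Finally, for $A>0$ we put
\[
M_{p,q}=\frac1{AC}\sum_{C\leq c<2C}\ \sum_{\substack{1\leq a\leq A\\(a,c)=1}}e(-(aq+bp)\cdot\omega)F_{p,q}(h,c).
\]

\section{Lemmas}

The first lemma is the classical estimate for a theta series.

\begin{lem}\label{theta}
Let $(a,c)=1$, $1\leq c\leq R$ and $|s|\leq3R/c$. Put $\lambda=1+|s|$ and $\rho=c\lambda/R$. Then
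\[
\theta(a/c+s/X)\ll R^{d/2}\rho^{-d/2}(1+\|a\omega\|/\rho)^{-J}.
\]
\end{lem}

{\it Proof.} Let $I(s,\xi)=\int w(x)e(sQ(x)-\xi\cdot x)\,dx$. By Poisson summation in residue classes modulo $c$, the left hand side is in modulus at most
\[
\Big(\frac Rc\Big)^d\sum_{k\in\ZZ^d}\Big|\sum_{r\,({\rm mod}\,c)}e\Big(\frac{aQ(r)+k\cdot r}{c}\Big)\Big|\,\Big|I\Big(s,\frac{R(k+a\omega)}{c}\Big)\Big|.
\]
The Gauss sum is $O(c^{d/2})$. Moreover $I(s,\xi)\ll\lambda^{-d/2}(1+|\xi|/\lambda)^{-J}$, by stationary phase if $|\xi|\ll\lambda$ and by partial integration otherwise. Since $\rho\ll1$, the lemma follows. \qed

\smallskip
The second estimate in (i) below is a weak form of results in \cite{Ma} and \cite{HKKL}. We write $Q^*(k)=(\det G)\,k\cdot G^{-1}k$ and $r(n)=\sum_{Q^*(k)=n}e(-k\cdot\alpha)$.

\begin{lem}\label{mean}
{\rm (i)} If $\alpha$ is of Roth type, $1/R\leq T\leq R^{d+2}$ and $N\geq2$, then
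\[
\int_{1/R}^T|\theta(t)|^2dt\ll TR^{d+\ep},\qquad\sum_{n\leq N^2}|r(n)|^2\ll N^{d+\ep}.
\]
{\rm (ii)} Let $d=4$, $Q(x)=|x|^2$ and $\kappa=1/400$. Suppose that some coordinate $\gamma$ of $\alpha$ satisfies
\begin{equation}\label{far}
\|k\gamma\|\geq R^{\kappa-1}\qquad\text{for all }1\leq k\leq R^\kappa.
\end{equation}
Then for fixed $T$ and every measurable $E\subset[1/R,T]$
\[
R^{-2}\int_E|\theta(t)|\,dt\ll_T|E|^{1/5}+R^{-\kappa/2}\log R.
\]
\end{lem}

{\it Proof.} By Dirichlet's theorem, every $t\in[1/R,T]$ satisfies $|tc-a|<1/R$ for some coprime $a,c$ with $1\leq c\leq R$. Then $1\leq a\leq2Tc$, and Lemma \ref{theta} applies with $|s|\leq R/c$.

\smallskip
(i) The vector $\omega$ is also of Roth type, so $\|a\omega\|\gg a^{-1/d-\ep}$ by Khintchine's transference principle \cite[Chapter IV]{Sc}. Thus the points $a\omega$, $0\leq a\leq A$, are $\gg A^{-1/d-\ep}$ apart modulo $\ZZ^d$. For every $y>0$, at most $O(A^{1+\ep}y^d)$ of those with $a\geq1$ satisfy $\|a\omega\|\leq y$. Hence
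\begin{equation}\label{sep}
\sum_{1\leq a\leq A}\rho^{-d}(1+\|a\omega\|/\rho)^{-d-1}\ll A^{1+\ep}.
\end{equation}
Each arc with denominator $c$ has length $2/(cR)$, so these arcs together contribute $O(TR^{d-1+\ep})$ to the integral. Summing over $c$ gives the first estimate.

Next let $w^*\in C_c^\infty(\RR)$ be equal to 1 on $[0,1]$. The sum in the second estimate is at most
\[
\int_0^1\Big|\sum_kw^*(Q^*(k)/N^2)e(tQ^*(k)-k\cdot\alpha)\Big|^2dt.
\]
The proof of Lemma \ref{theta} applies to the inner sum, with $N$ in place of $R$ and $\|c\alpha\|$ in place of $\|a\omega\|$. For $c\asymp C\leq N$ there are $O(C)$ values of $a$, and $|s|\ll N/C$. Summing over $c$ by \eqref{sep}, with $\alpha$ in place of $\omega$, we get a contribution $O(N^{d-1+\ep}C)$. The second estimate follows.

\smallskip
(ii) Let $0<\sigma\leq1$. On the arcs with $c>\sigma R$ we have $\theta(t)\ll R^2\sigma^{-2}$. The arcs with $c\asymp C\leq\sigma R$ contribute to $R^{-2}\int|\theta|$ at most a constant times
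\begin{equation}\label{arcs}
\int_{\RR}\frac1{\lambda^2C}\sum_{1\leq a\ll C}\Big(1+\frac{R\|2a\gamma\|}{C\lambda}\Big)^{-2}ds.
\end{equation}
Consider the integer points $(a,l)$ in the parallelogram $|a|\ll C$, $|2a\gamma-l|\leq y$. If they span the plane, their number is $O(Cy)$. Otherwise those with $a\geq1$ are multiples of a single point $(k,l_0)$ with $k\geq1$, and their number is $\ll\min(C/k,y/\|2k\gamma\|)$. By \eqref{far}, in both cases the number of points with $a\geq1$ is
\[
\ll Cy+CR^{-\kappa}+yR^{1-\kappa}.
\]
So the sum in \eqref{arcs} is $\ll C\lambda(C/R+R^{-\kappa})$. It is also $\ll C$, and on taking the geometric mean we see that \eqref{arcs} is $\ll(C/R+R^{-\kappa})^{1/2}$. Summing over dyadic $C$ we obtain
\[
R^{-2}\int_E|\theta(t)|\,dt\ll\sigma^{-2}|E|+\sigma^{1/2}+R^{-\kappa/2}\log R.
\]
It remains to choose $\sigma=\min(1,|E|^{2/5})$. \qed

\begin{lem}\label{cover}
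Let $1/H\leq\sigma\leq1$ and $T\geq1/L$. There is a set $\mm\subset[1/L,T]$, whose complement in $[1/L,T]$ has measure $O(\sigma T)$, such that
\[
\int_\mm|S(t)|^2dt\ll T\sup\Big|\sum_{p,q\in\ZZ^d}M_{p,q}\Big|.
\]
Here the supremum is over $\sigma L\leq C\leq L$ and $|\beta|\leq1/(CL)$, with $A=4TC$.
\end{lem}

{\it Proof.} Expand $|S(t)|^2$, denote by $m$ the difference of the two summation variables, and apply Poisson summation to the remaining one. This gives
\[
|S(t)|^2=\sum_{m,k\in\ZZ^d}e\Big(\frac{k\cdot m}2-k\cdot\alpha\Big)B\big(m,(2G)^{-1}k-tm\big).
\]
We add these identities for the centres $\alpha+j$, where $j$ runs over $(2G)^{-1}\ZZ^d/\ZZ^d$. Only the terms $k=2Gn$ with $n\in\ZZ^d$ survive, and by positivity
\[
|S(t)|^2\leq\det(2G)\,W(t),\qquad W(t)=\sum_{m,n\in\ZZ^d}e(-n\cdot\omega)B(m,n-tm).
\]
The unimodular substitution $m=cq+hp$, $n=aq+bp$ shows that
\[
W(a/c+\beta)=\sum_{p,q}e(-(aq+bp)\cdot\omega)F_{p,q}(h,c).
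\]

Every $t\in[1/L,T]$ satisfies $|tc-a|<1/L$ for some coprime $a,c$ with $1\leq c\leq L$ and $1\leq a\leq2Tc$. Let $\mm$ be the set where this holds with $c\geq\sigma L$. Its complement has measure at most $\sum_{c<\sigma L}2Tc\cdot2/(cL)\ll\sigma T$. Since $W\geq0$, the arcs with $C\leq c<2C$ contribute to $\int_\mm W$ at most
\[
AC\int_{|\beta|\leq1/(CL)}\sum_{p,q}M_{p,q}\,d\beta\ll\frac{TC}L\sup\Big|\sum_{p,q}M_{p,q}\Big|.
\]
Summing over dyadic $C$ completes the proof. \qed

\begin{lem}\label{modes}
Let $Z\geq\max(H^{3/2},|p|,|q|)$, $1\leq A\leq R^{d+3}$, and let $K\leq C$ be a positive integer. Suppose that for $n=p$ or for $n=q$ we have $\|kn\cdot\omega\|\geq1/\Delta$ for all $1\leq k\leq K$. Then
\begin{equation}\label{M1}
M_{p,q}\ll\frac{R^d}{H}Z^4\Big(\frac1K+R^\ep\frac\Delta A+R^\ep\frac{A^{1/2}}C\Big).
\end{equation}
If $A\geq C$, we also have
\begin{equation}\label{M2}
M_{p,q}\ll\frac{R^d}{H}\Big(\frac1K+\frac{\Delta C}A\Big).
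\end{equation}
\end{lem}

{\it Proof.} For real $\phi$ and bounded intervals $I_1\subset[0,a)$ and $I_2$ we have
\begin{equation}\label{kl}
\sum_{\substack{b\in I_1,\ c\in I_2\\ bc\equiv-1\,({\rm mod}\,a)}}e(b\phi)=\frac1a\sum_{\substack{b\in I_1,\ c\in I_2\\(b,a)=1}}e(b\phi)+O(a^{1/2+\ep}).
\end{equation}
Indeed, detecting $c\equiv-\bar b$ by additive characters leaves the error
\[
\ll\sum_{0<|l|\leq a/2}\frac1{|l|}\Big|\sum_{b\in I_1,\,(b,a)=1}e(b\phi+l\bar b/a)\Big|.
\]
The inner sum is $\ll(l,a)^{1/2}a^{1/2+\ep}$, by completion and Weil's bound for Kloosterman sums \cite[Corollary 11.12]{IK}.

Regard $F=HR^{-d}F_{p,q}$ as a function of real $h\in[0,3C]$ and $c\in[C,2C]$. From \eqref{Bder}, \eqref{mxi} and $R/C\leq H^{3/2}\leq Z$ we get
\[
(C\partial_h)^i(C\partial_c)^jF\ll Z^{2(i+j)}.
\]
We substitute $h=(1+bc)/a$ and apply \eqref{kl} with $\phi=-p\cdot\omega$. Partial summation in $b$ and $c$ shows that $AC\,HR^{-d}M_{p,q}$ equals
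\[
\sum_{C\leq c<2C}\sum_{k\leq A}\mu(k)\sum_{\substack{0\leq b<a\leq A\\k|a,\ k|b}}\frac{e(-(aq+bp)\cdot\omega)}{a}F\Big(\frac{1+bc}a,c\Big)+O(Z^4A^{3/2+\ep}).
\]
The inner sum is trivially $O(A/k^2)$, so the terms with $k>K$ contribute $O(AC/K)$. For $k\leq K$ we sum first over $b$ if $n=p$, and first over $a$ if $n=q$. Since $(1+bc)/a$ is monotonic in each of these variables, the factor $F$ has total variation $O(Z^2)$. The geometric sums are $O(\Delta)$, so the inner sum is $O(Z^2\Delta k^{-1}\log R)$. This proves \eqref{M1}.

For \eqref{M2} we fix $c$ and $h$, so that $a$ runs over a residue class modulo $c$. When $a$ increases by $c$, the vector $aq+bp$ increases by $cq+hp$. Hence
\[
M_{p,q}\ll\frac{R^d}{HC^2}\sum_{1\leq c,h\leq2C}\min\Big(1,\frac{C}{A\|(cq+hp)\cdot\omega\|}\Big).
\]
If $n=p$, then among $K$ consecutive values of $h$ at most one satisfies $\|(cq+hp)\cdot\omega\|<1/(2\Delta)$. If $n=q$, the same holds for $c$. This gives \eqref{M2}. \qed

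\smallskip
The last lemma deals with the terms to which Lemma \ref{modes} does not apply.

\begin{lem}\label{res}
Let $d=4$ and $Q(x)=|x|^2$. Let $\Lambda\subset\ZZ^4$ be orthogonal to a unit vector $\ell$, and suppose that $x\cdot\ell\neq0$ on the support of $w$. If $1/H\leq\sigma\leq1$ and $C\geq\sigma L$, then
\[
\sum_{p,q\in\Lambda}|F_{p,q}(h,c)|\ll R^4\sigma^{-3}H^{-1/2}.
\]
\end{lem}

{\it Proof.} The vectors $m$ and $\xi$ in \eqref{mxi} are orthogonal to $\ell$. We may assume that $|m|\ll R$, so that $U_0=1+H|m|/R\ll H$. On the support of the integrand of $B(m,\xi)$ we have
\[
|x|\ll R,\qquad|x\cdot\ell|\asymp R,\qquad|x\cdot m|\leq Y,\qquad\big||x+m/2|^2-X\big|\leq Y.
\]
Thus the projection of $x$ on $\ell^\perp$ lies in a set of volume $O(R^3/U_0)$. Once it is fixed, $x\cdot\ell$ lies in a set of measure $O(R/H)$. So the support has volume $O(R^4/(HU_0))$.

For a unit vector $z\perp\ell$ consider the operator
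\[
D=\partial_z-\frac{x\cdot z}{x\cdot\ell}\,\partial_\ell.
\]
It satisfies $D(x\cdot\xi)=z\cdot\xi$ and $D|x\pm m/2|^2=\pm z\cdot m$. Repeated partial integration with $D$ therefore gives
\[
B(m,\xi)\ll\frac{R^4}{HU_0}\Big(1+\frac{R|z\cdot\xi|}{1+H|z\cdot m|/R}\Big)^{-J}.
\]
We use this twice: with $z$ parallel to $\xi$, and with $z$ parallel to the component of $\xi$ orthogonal to $m$. (If one of these vectors vanishes, we use the trivial bound instead.) In the second case $R|z\cdot\xi|\gg|m\wedge\xi|=|p\wedge q|$. Writing $U=U_0+R|\xi|$ and taking the geometric mean, we obtain
\[
F_{p,q}\ll\frac{R^4}{HU}\Big(1+\frac UH\Big)^{-J}(1+|p\wedge q|)^{-J}.
\]
By \eqref{pq} we have $U\gg\sigma\sqrt H(|p|+|q|)$.

For $N\geq1$ there are $O(N^3)$ pairs $p,q\in\Lambda$ with $|p|+|q|\leq N$ and a prescribed value of $p\wedge q$. This is clear for the pairs with $p=0$, since $\Lambda$ lies in a hyperplane. If $p=kp_0\neq0$ with $p_0$ primitive, there are $O(N/|p_0|)$ choices for $k$, and then $O(N/|p_0|)$ choices for $q$. The sum of $N^2/|p_0|^2$ over $p_0\perp\ell$ with $|p_0|\leq N$ is $O(N^3)$, as claimed. Hence the sum in the lemma is
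\[
\ll\frac{R^4}H\Big(1+\sum_{N=2^j\geq1}\frac{N^2}{\sigma\sqrt H}\Big(1+\frac{\sigma N}{\sqrt H}\Big)^{-J}\Big)\ll R^4\sigma^{-3}H^{-1/2}.\qed
\]

\section{Proof of Theorem 1}

Here $d=4$ and $Q(x)=|x|^2$. We distinguish two cases, depending on $R=\sqrt X$.

\smallskip
Suppose first that no coordinate of $\alpha$ satisfies \eqref{far}. Then
\[
\alpha=y/k+\nu,\qquad 1\leq k\leq R^{1/100},\qquad|\nu|\leq2R^{\kappa-1},
\]
where $y\in\ZZ^4$ and $(y_1,\dots,y_4,k)=1$. Since $\alpha\notin\QQ^4$, we have $k\to\infty$ as $R\to\infty$ through such values. We use the following special case of Sardari's theorem \cite[Theorem 1.2]{Sa}.

\smallskip
{\sl Let $0<r<1$, let $k_0\geq1$ be an integer, and let $N$ be odd and larger than a sufficiently large constant times $(k_0/r)^7$. Suppose that $|z|^2=N$, $z\equiv z_0$ {\rm (mod $k_0$)} is solvable in $\ZZ_p^4$ for every prime $p$. Then there is a solution $z\in\ZZ^4$ with $z/\sqrt N$ within distance $r$ of any prescribed unit vector.}

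\smallskip
Choose $y_0\equiv-y$ (mod $k$) with at least one odd coordinate; then $8\nmid|y_0|^2$. After a permutation of the coordinates, an integer vector whose squared length is even has the form $(z_1+z_2,z_1-z_2,z_3+z_4,z_3-z_4)$ with $z\in\ZZ^4$. Applying this at most twice, we write $y_0=\Gamma z_0$, where $|z_0|^2$ is odd and $\Gamma$ is an integer matrix with $\Gamma^{\rm t}\Gamma=2^jI$, $j\leq2$. No prime factor of $2k$ divides $z_0$.

Let $N\equiv|z_0|^2$ (mod $8k$). For $z=z_0+4ku$ the equation $|z|^2=N$ reads
\[
z_0\cdot u+2k|u|^2=(N-|z_0|^2)/(8k).
\]
It is solvable in $\ZZ_p^4$ for $p|2k$ by Hensel's lemma. For the other primes it is solvable because every $p$-adic integer is a sum of four squares.

Put $u_0=(\frac12,\frac12,\frac12,\frac12)$ and choose $N$ in the above class with
\[
|2^jN/k^2-X-2R\,\nu\cdot u_0|\leq32/k.
\]
As $N\gg R^2$, Sardari's theorem applies with $k_0=4k$, $r=R^{-1/10}$ and the unit vector $2^{j/2}\Gamma^{-1}u_0$. For the resulting $z$, the point $x=(\Gamma z+y)/k$ lies in $\ZZ^4$ and satisfies $x-y/k=Ru_0+O(R^{9/10})$. Hence $x_i>\alpha_i$ and
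\[
|x-\alpha|^2=2^jN/k^2-2\nu\cdot(x-y/k)+|\nu|^2=X+O(1/k+R^{\kappa-1/10}).
\]
This settles the first case.

\smallskip
Suppose now that \eqref{far} holds for some coordinate. The group
\[
\Lambda=\{n\in\ZZ^4:n\cdot\alpha\in\QQ\}
\]
has rank at most 3, so it is orthogonal to a unit vector $\ell$. Choose $w$ with support in $\{x:x_i>0,\ x\cdot\ell\neq0\}$ and positive at some point of the unit sphere. Let $\psi\neq0$ be a real Schwartz function with compactly supported Fourier transform, and put $f(u)=(\eta^2-u^2)\psi(n_0u)^2$, where $n_0$ is so large that $\int f>0$. Fix $T\geq1$ such that $\hat f$ is supported in $[-T,T]$. Since $f(u)\leq0$ for $|u|\geq\eta$, it suffices to prove the positivity of
\begin{equation}\label{count}
\sum_{x\in\ZZ^4}v(x-\alpha)f(|x-\alpha|^2-X)=\int_{-T}^T\hat f(t)e(-Xt)S(t)\,dt.
\end{equation}
We keep $H$ fixed and let $R\to\infty$; the terms $o(1)$ below may depend on $H$.

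For $|t|\leq1/(10R)$, Poisson summation and partial integration show that $S(t)$ differs negligibly from $\int v(x)e(t|x|^2)\,dx$. This integral is $\ll R^4(1+Y|t|)^{-J}$. Thus, up to a negligible error, these $t$ contribute to \eqref{count}
\begin{equation}\label{main}
\int v(x)f(|x|^2-X)\,dx=(c_0+o(1))R^2,\qquad c_0=\frac12\int_{|x|=1}w\cdot\int_\RR f>0.
\end{equation}
Note that $c_0$ is independent of $H$. For $1/(10R)\leq|t|\leq2/R$ we have $S(t)\ll R^2$, by \eqref{conv} and Lemma \ref{theta} with $a=0$, $c=1$. These $t$ contribute $O(R)$.

Since $|S(-t)|=|S(t)|$, only the interval $[2/R,T]$ remains. Let $\mm$ be given by Lemma \ref{cover} with $\sigma=H^{-1/12}$. The set $E=[2/R,T]\setminus\mm$ has measure $\ll\sigma+o(1)$. In \eqref{conv} the range $|u|>Y/R$ is negligible, and for the other $u$ we apply Lemma \ref{mean}(ii) to $E+u/Y\subset[1/R,T+1]$. We find that
\[
R^{-2}\int_E|S(t)|\,dt\ll H^{-1/60}+o(1).
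\]

Next fix $(p,q)\notin\Lambda^2$. One of the numbers $p\cdot\omega$, $q\cdot\omega$ is irrational, so for each $K$ the hypothesis of Lemma \ref{modes} holds with $\Delta$ independent of $R$. Both $A$ and $C$ are of order $R$, with constants depending on $H$. Letting first $R$ and then $K$ tend to infinity in \eqref{M1}, we obtain $M_{p,q}=o(R^4)$, uniformly in $C$ and $\beta$. By \eqref{tail} and dominated convergence, the same holds for the sum over all these pairs. By Lemma \ref{res}, the pairs in $\Lambda^2$ contribute $O(R^4H^{-1/4})$. Hence Lemma \ref{cover} and the Cauchy-Schwarz inequality give
\[
R^{-2}\int_\mm|S(t)|\,dt\ll H^{-1/8}+o(1).
\]
In view of \eqref{main}, the quantity \eqref{count} equals $(c_0+O(H^{-1/60})+o(1))R^2$. It is positive if we first take $H$ and then $R$ large enough, and Theorem 1 is proved. \qed

\section{Proof of Theorem 2}

Choose $w=1$ on $\{x:Q(x)\leq2\}$ and put $H=R^{1/(9d^2)}$. We first show that
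\begin{equation}\label{L1}
\int_{1/H}^T|S(t)|\,dt\ll TR^{d/2+\ep}H^{-1/2}\qquad(1/H\leq T\leq R^{d+1}).
\end{equation}

We apply Lemma \ref{cover} with $\sigma=1/H$. By \eqref{tail}, up to a negligible error we may restrict to $|p|,|q|\leq Z$, where $Z$ is an integer with $H^{3/2}\leq Z\ll H^{3/2}=R^{1/(6d^2)}$. Let $K=Z^{2d+4}$. Since $\omega$ is of Roth type, for $(p,q)\neq(0,0)$ the hypothesis of Lemma \ref{modes} holds with some $\Delta\asymp(KZ)^{d+\ep}$. Now $2d^2+11d+13<6d^2$ for $d\geq4$, so for some $\delta_1>0$
\begin{equation}\label{size}
K^3\Delta Z\ll Z^{2d^2+11d+13+\ep}\ll R^{1-\delta_1}.
\end{equation}
Recall that $A=4TC$ and $C\geq R/Z$. If $T\geq K\Delta$ we use \eqref{M2}. If $1/H\leq T\leq K\Delta$ we use \eqref{M1}, noting that by \eqref{size}
\[
\frac\Delta A\ll\frac{\Delta Z^2}R\ll\frac{R^{-\delta_1}}K,\qquad\frac{A^{1/2}}C\ll\Big(\frac{K\Delta Z}R\Big)^{1/2}\ll\frac{R^{-\delta_1/2}}K.
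\]
In both cases $M_{p,q}\ll R^dH^{-1}Z^{-2d}$. There are $O(Z^{2d})$ pairs, and $M_{0,0}\ll R^d/H$. Therefore
\[
\int_\mm|S(t)|^2dt\ll TR^d/H.
\]
The rest of $[1/H,T]$ has measure $O(T/H)$, and $\int_{1/H}^T|S|^2\ll TR^{d+\ep}$ by \eqref{conv} and Lemma \ref{mean}(i). Applying the Cauchy-Schwarz inequality on each of the two sets proves \eqref{L1}.

\smallskip
Let now $\chi:\RR\to[0,1]$ be smooth, equal to 1 on $(-\infty,0]$ and to 0 on $[1,\infty)$. Let $f(u)$ be either $\chi(R^d(u-X))$ or $\chi(R^d(u-X)+1)$. These functions bound the characteristic function of $(-\infty,X]$ from above and below, and $\int f(Q(x))\,dx$ differs from the volume of the ellipsoid by $O(1)$. So it suffices to prove that
\begin{equation}\label{goal}
\sum_{x\in\ZZ^d}f(Q(x-\alpha))=\int f(Q(x))\,dx+O(R^{d/2+\ep}H^{-1/2}).
\end{equation}

Take a Schwartz function $\varphi$ with $\hat\varphi=1$ on $[-1,1]$, and write
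\[
\varphi_H(u)=H^{-1}\varphi(u/H),\qquad g=f-f*\varphi_H,\qquad f_0=f-gV_Y.
\]
Then $g$ is a Schwartz function, $\hat g(t)=0$ for $|t|\leq1/H$, and $\hat g(t)\ll|t|^{-1}(1+|t|R^{-d})^{-J}$. By \eqref{L1} and a dyadic decomposition
\begin{equation}\label{high}
\sum_{x\in\ZZ^d}(gV_Y)(Q(x-\alpha))=\int\hat g(t)S(t)\,dt\ll R^{d/2+\ep}H^{-1/2}.
\end{equation}
The integral $\int(gV_Y)(Q(x))\,dx$ is a constant multiple of $\int g(u)V_Y(u)u^{d/2-1}du$. It is negligible by Parseval's formula, since the Fourier transform of $V_Y(u)u^{d/2-1}$ is $\ll R^d(1+Y|t|)^{-J}$.

It remains to treat $f_0=f*\varphi_H+g(1-V_Y)$. This function equals 1 for $u\leq X-Y$, vanishes for $u\geq X+Y$, and satisfies $f_0^{(j)}(u)\ll H^{-j}(1+|u-X|/H)^{-J}$ for $j\geq1$. For $0\neq k\in\ZZ^d$ put $\nu=(k\cdot G^{-1}k)^{1/2}$. The Fourier transform of $f_0(Q(x))$ at $k$ is
\[
-\frac{\nu^{-d/2}}{\sqrt{\det G}}\int f_0'(u)u^{d/4}J_{d/2}(2\pi\nu\sqrt u)\,du\ll R^{(d-1)/2}\nu^{-(d+1)/2}\Big(1+\frac{H\nu}R\Big)^{-J},
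\]
by the asymptotic expansion of the Bessel function $J_{d/2}$ and partial integration. It depends only on $Q^*(k)$, and $\sum_{n\leq N^2}|r(n)|\ll N^{d/2+1+\ep}$ by Lemma \ref{mean}(i). Hence Poisson summation gives
\[
\sum_{x\in\ZZ^d}f_0(Q(x-\alpha))-\int f_0(Q(x))\,dx\ll R^{(d-1)/2}\sum_{N=2^j\geq1}N^{1/2+\ep}\Big(1+\frac{HN}R\Big)^{-J},
\]
which is $O(R^{d/2+\ep}H^{-1/2})$. Together with \eqref{high} this proves \eqref{goal}. Since $H^{-1/2}=R^{-1/(18d^2)}$, Theorem 2 follows. \qed

\end{document}
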